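\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\pty}{\operatorname{par}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\LP}{\mathrm{LP}}

\title{Vertex-Connectivity Network Design in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In vertex-connectivity survivable network design we must buy a cheap subgraph in which given pairs of terminals are joined by prescribed numbers of internally disjoint paths. Let $k$ be the largest of these numbers. The best known approximation ratios in planar graphs are $O(k^3\log n)$ for edge costs and $O(k^4\log n)$ for vertex costs. With vertex costs, no constant ratio was known even for $k=3$.

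We give an $O(k)$-approximation for planar graphs with costs on both vertices and edges. It builds on an idea of Adjiashvili from bulk-robust network design: in a plane graph, a small failure set is traced by a closed curve with few pieces, and one piece carries a large share of any fractional solution. We also prove that a strong dependence on $k$ is unavoidable. Even in planar graphs with $0/1$ edge costs, the problem cannot be approximated within $2^{\log^{1-\epsilon}n}$ unless NP has randomized quasi-polynomial algorithms, and the natural relaxation has integrality gap $k^{\Omega(1)}$.
\end{abstract}

\section{Introduction}

A network that must survive the loss of a few of its nodes needs several vertex-disjoint routes between its terminals. Finding a cheapest such network is the \textbf{vertex-connectivity survivable network design problem} (VC-SNDP). It is much less well understood than the version with edge failures, which has a $2$-approximation~\cite{Jain}. The difficulty is that a terminal of one pair may be a failing vertex for another pair, and this breaks the usual uncrossing arguments.

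In general graphs the problem is as hard as Label Cover when the requirements are large~\cite{KKL}. With costs on the vertices, it is as hard as Set Cover already when all requirements equal one~\cite{KleinRavi}. Planarity removes barriers of both kinds for related problems. Node-weighted Steiner forest has a constant-factor approximation in planar graphs~\cite{DHK}. Directed Steiner forest is Label Cover hard in general~\cite{DodisKhanna}, but has a polylogarithmic approximation in planar digraphs~\cite{CJplanar}.

Chekuri, Ene and Vakilian~\cite{CEV} studied node-weighted survivable network design in \textbf{planar graphs}. They obtained ratios independent of the size of the graph for edge- and element-connectivity. For vertex-connectivity they did so only when all requirements are at most two. This leaves two questions. Does planar VC-SNDP have a constant-factor approximation for every fixed bound on the requirements? And does planarity give a constant, or at least polylogarithmic, ratio when the requirements are unbounded? We answer the first question positively and the second negatively.

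\subsection{Results and methods}

We write $[m]=\{1,\dots,m\}$. An instance of VC-SNDP consists of an undirected graph $G=(V,E)$ on $n$ vertices, possibly with parallel edges, non-negative costs $w$ on $V\cup E$, and a set of \textbf{demands} $\{s,t\}$ with integer \textbf{requirements} $r(s,t)\ge1$. The endpoints of demands are called \textbf{terminals}. A subgraph is feasible if it contains $r(s,t)$ internally vertex-disjoint $s$-$t$ paths for every demand. Its cost is the total cost of its vertices and edges, and $\OPT$ is the minimum cost of a feasible subgraph. We let $k$ be the largest requirement. An instance is \textbf{edge-weighted} if all vertices have cost zero.

To our knowledge, the following are the best bounds known for planar graphs.

\begin{theorem}[\cite{ChuzhoyKhanna,CEV}]\label{thm:old}
In planar graphs, VC-SNDP has an $O(k^3\log n)$-approximation for edge-weighted instances and an $O(k^4\log n)$-approximation for general costs. For $k\le2$ it has a $13$-approximation.
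\end{theorem}

The first of these bounds makes no use of planarity.

\subsubsection{Contribution}

Our first result removes the dependence on $n$ and makes the dependence on $k$ linear.

\begin{theorem}\label{thm:alg}
There is a randomized polynomial-time algorithm for VC-SNDP in planar graphs, with costs on vertices and edges, that always returns a feasible subgraph and has expected cost $O(k)\cdot\LP$. Here $\LP\le\OPT$ is the value of the natural linear relaxation.
\end{theorem}

In particular, there is a constant-factor approximation for every fixed $k$. The same holds on every fixed surface. Our second result shows that planarity does not remove the Label Cover barrier.

\begin{theorem}\label{thm:hard}
Let $\epsilon>0$. Unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(n^{\mathrm{polylog}\,n})$, VC-SNDP in planar graphs cannot be approximated in randomized polynomial time within a factor $2^{\log^{1-\epsilon}n}$. Unless $\mathrm{NP}\subseteq\mathrm{BPP}$, it cannot be approximated within any constant factor. Both statements hold for edge-weighted instances with costs in $\{0,1\}$ in which the edges of cost zero already provide $r(s,t)-1$ paths for every demand.
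\end{theorem}

We know of no earlier super-constant lower bound for the planar problem. The same construction gives an unconditional statement.

\begin{theorem}\label{thm:gap}
There is a constant $\delta>0$ and there are edge-weighted planar instances with arbitrarily large $k$ such that $\OPT\ge k^{\delta}\cdot\LP>0$.
\end{theorem}

The integrality gap in planar graphs is therefore $k^{\Theta(1)}$. We do not determine the exponent.

\subsubsection{Our methods}

The starting point is Adjiashvili's algorithm for bulk-robust $s$-$t$ connection and spanning trees in planar graphs~\cite{Adj}, which deals with edge costs and explicit lists of edge failures. He observes that a minimal cut of $i$ edges in the current solution runs through exactly $i$ of its faces. One of these faces carries a $1/i$ fraction of the fractional cover of the cut. Inside a face the cut is a chord, and covering chords has a constant integrality gap.

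We use the same accounting for vertex failures. A set of fewer than $k$ failed vertices that separates two terminals is traced by a closed curve, and it splits this curve into fewer than $k$ pieces. The relaxation forces total length at least one on these pieces, so it suffices to block every piece whose ends are $\Omega(1/k)$ apart.

The rounding of~\cite{Adj} splits solutions into paths, which is too expensive when vertices have costs. We instead block all pieces at once with a low-diameter decomposition of the vertex-face incidence graph. This also makes augmentation phases unnecessary. A parity argument shows that replacing the pieces by short ones still produces a separator.

The lower bound uses the chord picture in the opposite direction. We show that failing terminals let every demand select its own chord of one common disk, and ask that the chord be made longer. We then draw a Label Cover instance in this disk along straight lines of many slopes. The edge lengths are chosen so that a shortest path never turns at a crossing.

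Several ingredients are borrowed. Low-diameter decompositions of planar graphs are due to Klein, Plotkin and Rao~\cite{KPR}. They were used to round cut relaxations in~\cite{TardosVazirani}, and a related rounding was used for a planar path problem in~\cite{KLSS}. Describing separators by curves in the incidence graph is standard~\cite{SeymourThomas}, as is describing cuts by parity and homology~\cite{CEN}. Lattice lines serve as unique shortest paths in lower bounds for distance preservers~\cite{CoppersmithElkin}. Replicating a covering instance at random to make its constraints nearly disjoint is in the spirit of~\cite{KAR}.

\subsubsection{Organization}

After a review of related work, Section~\ref{sec:alg} proves Theorem~\ref{thm:alg}. Section~\ref{sec:ext} treats other surfaces and further extensions. Appendix~\ref{apx:hard} proves Theorems~\ref{thm:hard} and~\ref{thm:gap}.

\subsection{Related work}

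Edge-weighted VC-SNDP has a $2$-approximation for $k\le 2$, and so does element-connectivity, where terminals never fail~\cite{FJW}. Chuzhoy and Khanna~\cite{ChuzhoyKhanna} reduce VC-SNDP to $O(k^3\log n)$ element-connectivity instances. Recent work on the online problem~\cite{LMT} still refers to this bound for the offline problem. In general graphs there is also a lower bound of $k^{\Omega(1)}$~\cite{CCK}.

Ratios independent of $n$ are known for edge-weighted instances with special demands. These include rooted demands~\cite{Nutov} and the spanning case, for which constant factors were obtained very recently~\cite{BelgiNutov,kCSS}. In planar graphs there are approximation schemes for a two-edge-connectivity problem~\cite{BorradaileKlein} and for several spanning connectivity problems~\cite{NTZ}. None of these results covers arbitrary vertex-connectivity demands. For non-uniform edge failures in general graphs see Chekuri and Jain~\cite{CJbulk}.

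\section{Vertex-connectivity network design in planar graphs}\label{sec:alg}

We first state the relaxation. We then describe separators in terms of the embedding, and finally give the rounding and its analysis.

\subsection{The relaxation}

We assume that the instance is feasible. By treating components separately, we also assume that $G$ is connected. Subdivide every edge by a new vertex, and move the cost of the edge to that vertex. This preserves planarity and the optimum. From now on only vertices have costs, no two terminals are adjacent, and a solution is a set $S\subseteq V$ that stands for the induced subgraph $G[S]$.

An \textbf{$s$-$t$ separator} is a set $Y\subseteq V\setminus\{s,t\}$ that meets every $s$-$t$ path of $G$. We write $x(Y)=\sum_{v\in Y}x_v$. The natural relaxation is
\[
\LP=\min\left\{\sum_{v\in V}w(v)x_v \;:\;
\begin{array}{l}
x\in[0,1]^V,\quad x_v=1\text{ for every terminal }v,\\[2pt]
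x(Y)\ge r(s,t)\text{ for every demand }\{s,t\}\text{ and $s$-$t$ separator }Y
\end{array}\right\}.
\]
Every feasible subgraph satisfies these constraints, so $\LP\le\OPT$. A violated constraint can be found by one minimum vertex cut computation per demand. Hence an optimal solution $x$ can be computed in polynomial time. We fix it for the rest of the section.

\subsection{Separators and the embedding}

Fix a plane embedding of $G$. A \textbf{corner} at a vertex $v$ is the angle between two edges that are consecutive around $v$. A vertex of degree one has a single corner. Every corner lies in one face.

\begin{definition}
The \textbf{radial graph} $R$ has a node for every vertex and for every face of $G$. For every corner it has an edge joining the vertex of the corner to the face containing it. A set $Z$ of corners is \textbf{even} if it has even degree at every node of $R$. We write $V(Z)$ for the set of vertices of $G$ that have a corner in $Z$.
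\end{definition}

The graph $R$ is planar. Even sets form a vector space over $\mathbb Z_2$, with symmetric difference as addition. For $B\subseteq E$, let $\partial B$ be the set of corners for which exactly one of the two bounding edges is in $B$. Then $V(\partial B)$ consists of the vertices that are incident both to an edge in $B$ and to an edge outside $B$.

The sets $\partial B$ are the edge cuts of the medial graph of $G$, whose nodes are the edges of $G$ and whose edges are the corners. Since $R$ is the planar dual of the medial graph, the duality of cuts and cycles gives
\begin{equation}\label{eq:dual}
Z\text{ is even}\quad\Longleftrightarrow\quad Z=\partial B\text{ for some }B\subseteq E.
\end{equation}

Now fix a demand $\{s,t\}$ and a simple $s$-$t$ path in $G$, with first edge $e_s$ and last edge $e_t$. At each inner vertex of the path, mark the corners that are swept when turning clockwise from the incoming edge to the outgoing edge. Let $\pty(Z)\in\mathbb Z_2$ be the parity of the number of marked corners in $Z$. This is a linear function of $Z$.

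At an inner vertex, $\partial B$ contains an odd number of marked corners if and only if exactly one of the two path edges at that vertex is in $B$. Summing along the path gives
\begin{equation}\label{eq:par}
\pty(\partial B)=\mathbf 1_B(e_s)+\mathbf 1_B(e_t)\pmod 2 .
\end{equation}

\begin{lemma}\label{lem:parity}
The following statements hold.
\begin{enumerate}
\item[(a)] For every $s$-$t$ separator $Y$ there is a set $B\subseteq E$ with $V(\partial B)\subseteq Y$ and $\pty(\partial B)=1$.
\item[(b)] If $\pty(\partial B)=1$ and $s,t\notin V(\partial B)$, then $V(\partial B)$ is an $s$-$t$ separator.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $K$ be the component of $s$ in $G-Y$, and let $B$ be the set of edges with an endpoint in $K$. A vertex of $V(\partial B)$ lies outside $K$ and has a neighbor in $K$, so it belongs to $Y$. We have $e_s\in B$. We also have $e_t\notin B$, because $t$ is neither in $K$ nor in $Y$. Now apply~\eqref{eq:par}.

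For (b), note that $B$ contains all or none of the edges at $s$, and likewise at $t$. By~\eqref{eq:par}, it contains the edges at exactly one of these two vertices. So every $s$-$t$ path has two consecutive edges of which exactly one is in $B$. Their common vertex lies in $V(\partial B)$.
\end{proof}

\subsection{Rounding the relaxation}

Give every edge of $R$ at a vertex $v\in V$ the length $x_v/2$. The length of a simple path between two faces is then the sum of $x_v$ over the vertices of $G$ on it. We use the following padded decomposition theorem. The form stated here is due to Abraham, Gavoille, Gupta, Neiman and Talwar, who strengthened the result of~\cite{KPR}.

\begin{theorem}[\cite{AGGNT}]\label{thm:padded}
There is a constant $\beta$ with the following property. Given a $K_h$-minor-free graph with non-negative edge lengths and a number $\Delta>0$, one can sample in polynomial time a partition of its nodes into \textbf{clusters} such that
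\begin{enumerate}
\item[(i)] any two nodes of a cluster are at distance at most $\Delta$ in the graph, and
\item[(ii)] for every node and every $\rho\ge0$, the closed ball of radius $\rho$ around the node meets more than one cluster with probability at most $\beta h\rho/\Delta$.
\end{enumerate}
\end{theorem}

Edges of length zero are handled by contracting them first.

\subsubsection{The algorithm}

Set $\Delta=1/(3k)$ and apply Theorem~\ref{thm:padded} to $R$ with $h=5$. Return
\[
S=\{v\in V : x_v\ge\Delta\}\;\cup\;\{v\in V:\text{the faces incident to $v$ are not all in one cluster}\}.
\]
The set $S$ contains all terminals. The faces incident to $v$ lie in the ball of radius $x_v/2$ around $v$. Therefore
\begin{equation}\label{eq:cost}
\Pr[v\in S]\le\Bigl(1+\frac{\beta h}{2}\Bigr)\frac{x_v}{\Delta}=O(k)\,x_v .
\end{equation}

\subsubsection{Shortening the pieces}

Fix any outcome $S$, and a set $X\subseteq V$ of at most $k-1$ failed vertices. We call an even set $Z$ \textbf{light} if $x(V(Z)\setminus X)<3k\Delta$. The next lemma is the main step. It shows that a curve which meets the solution only in $X$ can be assembled from light curves.

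\begin{lemma}\label{lem:light}
Every even set $Z$ with $V(Z)\subseteq X\cup(V\setminus S)$ is a sum of light even sets.
\end{lemma}

\begin{proof}
An even set is a disjoint union of simple cycles of $R$, so we may assume that $Z$ is a simple cycle. Let it visit the nodes $f_0,v_1,f_1,\dots,v_m,f_m=f_0$, where the $f_j$ are faces and the $v_j$ are distinct vertices. We identify a walk in $R$ with the set of edges that it traverses an odd number of times. A closed walk then gives an even set.

In every cluster that contains a face, choose one face as its center. For a face $f$, let $P_f$ be a shortest path in $R$ from $f$ to the center of its cluster. The vertices of $G$ on $P_f$ have total $x$-value at most $\Delta$.

For $j\in[m]$, let $W_j$ be the following walk. It starts at the center of the cluster of $f_{j-1}$ and follows $P_{f_{j-1}}$ backwards to $f_{j-1}$. It then follows the two edges of $Z$ through $v_j$ to $f_j$, and finally follows $P_{f_j}$. The paths $P_{f_j}$ cancel in pairs, so $Z=W_1+\dots+W_m$.

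Suppose that $v_j\notin X$. Then $v_j\notin S$, so $x_{v_j}<\Delta$ and the faces $f_{j-1}$ and $f_j$ lie in the same cluster. Thus $W_j$ is a closed walk whose vertices have total $x$-value less than $3\Delta$. It is light.

At most $|X|$ walks remain, namely those with $v_j\in X$. Since the omitted walks are closed, the remaining ones concatenate in their cyclic order to a single closed walk, which may be empty. Its vertices outside $X$ lie on at most $2|X|$ of the paths $P_f$. Their total $x$-value is at most $2\Delta|X|<3k\Delta$, so this walk is light as well.
\end{proof}

\subsubsection{Putting it all together}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
By~\eqref{eq:cost}, the expected cost of $S$ is $O(k)\cdot\LP$. It remains to prove that every outcome is feasible.

Suppose that $G[S]$ has fewer than $r(s,t)$ internally disjoint paths for some demand $\{s,t\}$. Since $s$ and $t$ are not adjacent, Menger's theorem gives a set $X\subseteq S\setminus\{s,t\}$ with $|X|\le r(s,t)-1$ that separates them in $G[S]$. Then $X\cup(V\setminus S)$ is an $s$-$t$ separator of $G$.

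By Lemma~\ref{lem:parity}(a), there is an even set $Z$ with $V(Z)\subseteq X\cup(V\setminus S)$ and $\pty(Z)=1$. By Lemma~\ref{lem:light} and linearity, some light even set $Z'$ has $\pty(Z')=1$. As $3k\Delta=1$, we have
\[
x(V(Z')\setminus X)<1 .
\]
The terminals $s$ and $t$ have $x$-value one and are not in $X$, so they are not in $V(Z')$. By~\eqref{eq:dual} and Lemma~\ref{lem:parity}(b), the set $V(Z')$ is an $s$-$t$ separator. But
\[
x(V(Z'))<|X|+1\le r(s,t),
\]
which contradicts the feasibility of $x$.
\end{proof}

\section{Other surfaces and further extensions}\label{sec:ext}

\subsection{Graphs of bounded genus}

Suppose that $G$ is given with a cellular embedding in a surface of Euler genus $g$. We show that the algorithm has ratio $O(k(g+1)^{3/2})$ when it is run with $\Delta=1/(3k(g+1))$.

The radial graph embeds in the same surface, so it excludes $K_h$ as a minor for some $h=O(\sqrt{g+1})$. The cost bound follows as in~\eqref{eq:cost}. The marked corners can be defined using either direction of rotation at each vertex. Equation~\eqref{eq:par} and Lemmas~\ref{lem:parity} and~\ref{lem:light} then hold with the same proofs. Only~\eqref{eq:dual} changes. The sets $\partial B$ now form a subspace of the even sets, and the quotient is the first homology group of the surface over $\mathbb Z_2$, which has dimension $g$.

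Consider the linear map that sends an even set to its homology class together with its parity. Its target has dimension $g+1$. In the proof of Theorem~\ref{thm:alg}, the set $Z=\partial B$ is a sum of light sets. Hence some sum $Z'$ of at most $g+1$ of these light sets has the same image as $Z$. This means that $Z'=\partial B'$ for some $B'$ and that $\pty(Z')=1$. Moreover, $x(V(Z')\setminus X)<3k\Delta(g+1)=1$. The proof ends as before.

\subsection{Further extensions}

The inapproximability factors of Theorem~\ref{thm:hard} also hold when every edge has cost one. Let $m$ be the number of edges of cost zero in a hard instance. Replace each edge of cost one by a path of $m$ edges, and then give every edge cost one. The new optimum lies between $m\cdot\OPT$ and $m(\OPT+1)$, and $\OPT\ge1$.

Two questions remain. One is the correct exponent of $k$ for planar graphs. The other is whether Theorem~\ref{thm:alg} extends to all proper minor-closed classes. Theorem~\ref{thm:padded} is available there, but the radial graph is not.

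\appendix

\section{Proofs of Theorems~\ref{thm:hard} and~\ref{thm:gap}}\label{apx:hard}

We reduce Label Cover to a problem about distances in a plane graph, and we reduce that problem to VC-SNDP. We begin with the second reduction. Both reductions are analyzed for fractional solutions, as this is needed for Theorem~\ref{thm:gap}.

\subsection{From chords to vertex-connectivity}

\begin{definition}
An instance of the \textbf{chord lengthening problem} consists of a plane graph $N$ drawn in a vertical strip, together with the following data.
\begin{itemize}
\item There are nodes $a_1,\dots,a_P$ on the left border, numbered downwards, and nodes $b_1,\dots,b_Q$ on the right border, numbered upwards. Every component of $N$ contains some $a_p$.
\item Some edges are \textbf{gates}. Every other edge has a positive integer length.
\item There is a non-empty list of \textbf{chords} $(p,q)$, each with an integer threshold $\theta_{pq}\ge 1$. For each chord, $a_p$ and $b_q$ lie in the same component.
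\end{itemize}
All numbers are given in unary. For a vector $z$ with an entry in $[0,1]$ for each gate, let $\dist_z$ be the distance in $N$ when the gates have these lengths. We call $z$ feasible if $\dist_z(a_p,b_q)\ge\theta_{pq}$ for every chord. The goal is to find a feasible $0/1$ vector with as few ones as possible.
\end{definition}

We will build a planar graph $G$ with one edge of cost one for each gate. All other edges and all vertices have cost zero. Given $z$, let each gate edge have the corresponding entry of $z$ as its capacity, and let all other edges and all vertices have capacity one. Let $\kappa_z(s,t)$ be the minimum capacity of a set of edges and of vertices other than $s,t$ that meets all $s$-$t$ paths.

For integral $z$, Menger's theorem says that $\kappa_z(s,t)$ is the number of internally disjoint $s$-$t$ paths available from the free edges and the bought gate edges. For fractional $z$, the inequalities $\kappa_z(s,t)\ge r(s,t)$ are the constraints of the relaxation, with value one on everything that has cost zero.

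\begin{lemma}\label{lem:interface}
In polynomial time one can construct such a graph $G$, vertices $s_p$ and $t_q$, and integers $c_{pq}\ge0$, with the following property. Put $r(s_p,t_q)=c_{pq}+\theta_{pq}$ for every chord, and let $k$ be the largest of these requirements. Then for every $z$ and every chord,
\[
\min\{\kappa_z(s_p,t_q),\,k\}=\min\{c_{pq}+\dist_z(a_p,b_q),\,k\}.
\]
In particular, $z$ meets all requirements if and only if it is feasible for the chords.
\end{lemma}

\begin{proof}
The construction has three steps.

\medskip\noindent\emph{Step 1: selecting a chord.}
Let $\Gamma$ be the sum of $P+Q+1$, the number of gates, and the total length of the other edges of $N$. To the left of the strip, draw a path $\hat a_1,\dots,\hat a_{P+1}$ going downwards. To the right, draw a path $\hat b_1,\dots,\hat b_{Q+1}$ going upwards. The edges of these two paths are called \textbf{switches} and have length one.

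For $p\in[P]$ add an \textbf{exit} $\hat a_pa_p$ of length $(P+1-p)\Gamma$. For $q\in[Q]$ add an exit $\hat b_qb_q$ of length $(Q+1-q)\Gamma$. Finally, add an edge $e_0=\hat a_1\hat b_1$ of length one that passes above the drawing and then to the right of the right path. The resulting plane graph $\hat N$ is connected, and $e_0$ lies on a cycle. One of the two faces at $e_0$, say $f$, borders all left switches. The other one, $f'$, borders all right switches.

For a chord $(p,q)$, call $\hat a_p\hat a_{p+1}$ and $\hat b_q\hat b_{q+1}$ its \textbf{own switches}. Put
\[
c_{pq}=p+q-1+(P+1-p)\Gamma+(Q+1-q)\Gamma .
\]
We claim that the shortest cycle through $e_0$ that avoids the own switches has length $c_{pq}+\dist_z(a_p,b_q)$.

This length is attained by the cycle that uses the exits at $\hat a_p$ and $\hat b_q$, with a shortest path in $N$ between them. It is smaller than the total length of these two exits plus $\Gamma$. Now consider any cycle through $e_0$ that avoids the own switches. It uses a left exit of index at most $p$ and a right exit of index at most $q$. If one of these indices is smaller, or if the cycle uses a third exit, its length is at least the total length of the exits $p$ and $q$ plus $\Gamma$. Otherwise it has the form just described, with some $a_p$-$b_q$ path in $N$. The claim follows.

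\medskip\noindent\emph{Step 2: passing to the dual.}
Take the planar dual of $\hat N$, and call its vertices \textbf{face vertices}. Keep the dual edge of each gate as a gate edge. Replace the dual edge of each switch by a new vertex, called a \textbf{hub}, that is joined to each of the two ends by $k$ parallel edges. Replace the dual of every other edge, of length $\ell$, by $\ell$ parallel edges. Call the resulting plane graph $G_0$. Let $s_p$ and $t_q$ be the hubs of $\hat a_p\hat a_{p+1}$ and $\hat b_q\hat b_{q+1}$.

By a cut of $G_0$ we mean a set of edges and of hubs other than $s_p,t_q$ that meets all $s_p$-$t_q$ paths. Face vertices cannot be part of a cut.

A cycle through $e_0$ that avoids the own switches separates $f$ from $f'$. Both faces at the own left switch lie on the side of $f$, and both faces at the own right switch lie on the side of $f'$. So the edges and hubs corresponding to the cycle form a cut, whose capacity is the length of the cycle.

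Conversely, take a cut of capacity less than $k$. Call a switch destroyed if its hub is in the cut. Call any other edge of $\hat N$ destroyed if all its copies are in the cut. The total length of the destroyed edges is at most the capacity of the cut, and the own switches are not destroyed. Every hub outside the cut keeps an edge to each of its two ends. In particular, $s_p$ stays adjacent to $f$, and $t_q$ stays adjacent to $f'$. Hence the duals of the destroyed edges separate $f$ from $f'$ in the dual of $\hat N$. By planar duality, the destroyed edges contain a cycle through $e_0$.

Together with Step~1, this proves the formula of the lemma for cuts of $G_0$.

\medskip\noindent\emph{Step 3: protecting the face vertices.}
Replace each face vertex of degree $d$ by a cylindrical grid with $k$ concentric rings and $\max\{d,3\}$ spokes. Attach the $d$ edge ends to the outer ends of distinct spokes, in their cyclic order. This gives the planar graph $G$.

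Every cut of $G_0$ also separates $s_p$ from $t_q$ in $G$. Conversely, let $Y$ separate them in $G$, with capacity less than $k$. We may replace each grid edge in $Y$ by one of its endpoints. Now form $Y_0$ from $Y$ by replacing each grid vertex with the edge of $G_0$ attached to its spoke, if there is one. The capacity does not increase.

Suppose that an $s_p$-$t_q$ path of $G_0$ avoids $Y_0$. At each face vertex it enters and leaves by edges whose spokes avoid $Y$. Some ring of that grid also avoids $Y$, since $Y$ has fewer than $k$ vertices. So the path lifts to a path of $G$ that avoids $Y$, which is a contradiction. Thus $Y_0$ is a cut of $G_0$, and the lemma follows.
\end{proof}

\subsection{From Label Cover to chords}

A \textbf{Label Cover} instance consists of a bipartite graph with sides $U$ and $W$, whose edges are called \textbf{constraints}. It has an alphabet $\Sigma$ for $U$, an alphabet $[L]$ for $W$, and a map $\pi_{uw}:\Sigma\to[L]$ for each constraint $uw$. A labeling satisfies $uw$ if $\pi_{uw}$ sends the label of $u$ to the label of $w$. The value $\val$ of the instance is the largest fraction of constraints satisfied by one labeling.

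\begin{theorem}[\cite{ALMSS,Raz}; see~\cite{Feige} for regularity]\label{thm:lc}
There is a constant $\gamma>0$ with the following property. For every integer $\ell\ge1$, a 3SAT formula of size $m$ can be transformed in time $m^{O(\ell)}$ into a Label Cover instance on a biregular graph. The value of the instance is $1$ if the formula is satisfiable, and at most $2^{-\gamma\ell}$ otherwise.
\end{theorem}

We may assume that the graph is regular and that $|U|=|W|=n_0$. To achieve this, take $|W|$ copies of each vertex of $U$ and $|U|$ copies of each vertex of $W$, and repeat each constraint between all copies of its ends. The value is unchanged, as one sees by picking a random copy of each vertex.

\subsubsection{The drawing}

An \textbf{item} is a pair consisting of a vertex and a label from its alphabet. Number the items from $1$ to $\nu$, and put
\[
T=2L,\qquad J=T(\nu+1),\qquad D=6T\nu,\qquad A=DJ,\qquad \eta=\frac1{8(3L+1)} .
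\]
We use coordinates $(x,y)$ in the strip $0\le x\le J$. The multiples of $\nu+1$ cut the strip into $T$ \textbf{rounds}. Within each round, the $\nu$ interior integer abscissas are called \textbf{layers}, and they represent the $\nu$ items in order. A \textbf{site} is a lattice point $(x,y)$ such that $x$ is a layer and $y\in[2A]$. There are $2AT\nu$ sites.

For each $a\in[A]$ and $d\in[D]$, consider the \textbf{line} $y=a+dx$. It contains one site in each layer. Independently for each line, choose a uniformly random constraint. This is the only random step of the reduction.

Fix a line, and let $uw$ be its constraint. We associate with it a directed graph on the nodes $(i,j)$, where $0\le i\le T$ and $0\le j\le L$. In round $i\in[T]$ this graph has the following arcs:
\begin{itemize}
\item for $0\le j\le L$, a \textbf{rail} from $(i-1,j)$ to $(i,j)$, of height $3j$;
\item for $j\in[L]$, two \textbf{rungs} from $(i-1,j-1)$ to $(i,j)$, namely a $w$-rung of height $3j-2$ and a $u$-rung of height $3j-1$. We say that they belong to label $j$.
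\end{itemize}
A \textbf{route} is a directed path from the source $(0,0)$ to the sink $(T,L)$. A route uses exactly one rung of each label, in increasing order of labels and in distinct rounds.

We draw this graph close to its line. For an integer $x$ with $0\le x\le J$, define
\[
\sigma(x)=\begin{cases}
3j-2&\text{if $x$ is a layer of the item $(w,j)$,}\\
3\pi_{uw}(\alpha)-1&\text{if $x$ is a layer of the item $(u,\alpha)$,}\\
-1&\text{otherwise.}
\end{cases}
\]
Let $\mathrm{pt}(x,h)=\bigl(x,\;a+dx+\eta(h-\sigma(x))\bigr)$. Place the node $(i,j)$ at $\mathrm{pt}(i(\nu+1),3j)$. Draw an arc of height $h$ as the polygonal path from its tail to its head through the points $\mathrm{pt}(x,h)$, where $x$ runs over the layers of its round. The drawing has the following properties.

\begin{enumerate}
\item[(D1)] Arcs of the same line meet only in common endpoints. Indeed, their vertical order is the same at all integer abscissas of a round, apart from ties at its two ends.
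\item[(D2)] The drawing stays within vertical distance $1/8$ of its line. Hence the drawings of distinct parallel lines are disjoint, and every segment has slope $d+\xi$ with $|\xi|\le1/4$.
\item[(D3)] In each round, the $w$-rung of label $j$ passes through the site of the line for the item $(w,j)$. The $u$-rung of label $j$ passes through the sites of the line for the items $(u,\alpha)$ with $\pi_{uw}(\alpha)=j$. The drawing meets no other site, and no other arc of the line meets these sites.
\end{enumerate}

Overlay the drawings of all lines. By (D2), segments of different lines do not overlap. Put a node at every segment endpoint and at every intersection point. Every edge of the resulting plane graph belongs to exactly one line. We call the slope $d$ of that line the \textbf{type} of the edge.

Now split every node that is a site into two nodes joined by a gate. One of them receives the edges arriving from the left, and the other receives the edges leaving to the right. This preserves planarity and defines $N$. The nodes $a_p$ and $b_q$ are the positions of the sources and the sinks. Each line gives one chord, from its source to its sink, and distinct lines give distinct chords. The drawing of each line is connected, so the conditions on the components of $N$ hold.

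\subsubsection{The lengths}

For $d\in[D]$ define the linear function
\[
\varphi_d(x,y)=(D^2+1-d^2)\,x+2dy .
\]
For an edge $e$ that is not a gate, let $\varphi_d(e)$ be the value at its right end minus the value at its left end. Suppose that $e$ has type $d'$, slope $d'+\xi$ and horizontal extent $\tau$. Direct computation gives $\varphi_d(e)\ge\tau$, and for $d\ne d'$,
\begin{equation}\label{eq:convex}
\varphi_{d'}(e)-\varphi_d(e)=\tau\bigl((d'-d)^2+2(d'-d)\xi\bigr)\ge\tau/2 .
\end{equation}

At integer abscissas, all ordinates in the drawing are multiples of $\eta$. Any two slopes differ by less than $D$. So the abscissa of every node is a fraction with denominator at most $D/\eta$, and therefore $\tau\ge(\eta/D)^2$.

Put $\Phi_d=\lfloor 8(D/\eta)^2\varphi_d\rfloor$, and define $\Phi_d(e)$ as the difference between the two ends, as before. Rounding changes each such difference by less than one. Hence, for an edge $e$ of type $d'$,
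\begin{equation}\label{eq:int}
\Phi_d(e)\ge1\quad\text{for all }d,\qquad\qquad \Phi_{d'}(e)\ge\Phi_d(e)+1\quad\text{for }d\ne d' .
\end{equation}

Give an edge $e$ of type $d'$ the length $\Phi_{d'}(e)$. Give the chord of a line of slope $d$ the threshold
\[
\Phi_d(\text{sink})-\Phi_d(\text{source})+1 .
\]
The size of $N$ and all these numbers are polynomial in the size of the Label Cover instance.

\begin{lemma}\label{lem:routes}
A vector $z$ satisfies the chord of a line if and only if, on every route of that line, the entries of $z$ at the gates sum to at least one. For $z=0$, the distance between source and sink is one less than the threshold.
\end{lemma}

\begin{proof}
Let $d$ be the slope of the line. Both ends of a gate are given the $\Phi_d$-value of their site. The \emph{excess} of a step along an edge is the length of the edge minus the increase of $\Phi_d$ in that step. The length of a source-sink path is the threshold minus one, plus the total excess of its steps.

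The excess of a gate is its entry in $z$. An edge of type $d$ traversed to the right has excess zero. By~\eqref{eq:int}, every other step has excess at least one.

So a simple path that is shorter than the threshold uses only gates and rightward edges of type $d$. By (D2) it stays in the drawing of its own line, and by (D1) it is a route. The total excess of a route is the sum of $z$ over its gates. Both claims follow.
\end{proof}

\subsection{Completeness and soundness}

Put $B=4n_0TA$. We identify a $0/1$ vector with a set of sites. Sites that are not gates play no role in feasibility. The set of all gates is feasible, because for each constraint some label $j$ has a preimage, and then both rungs of label $j$ contain a gate in every round.

\begin{lemma}\label{lem:complete}
If $\val=1$, then for every outcome of the random choices there is a feasible set of at most $B$ gates.
\end{lemma}

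\begin{proof}
Take a labeling that satisfies all constraints, and buy all gates in the layers of its $2n_0$ items. There are at most $2n_0\cdot T\cdot 2A=B$ of them. Consider a line with constraint $uw$, and let $j$ be the label of $w$. By (D3), both rungs of label $j$ contain a bought gate in every round. Every route uses one of these rungs, so Lemma~\ref{lem:routes} applies.
\end{proof}

\begin{lemma}\label{lem:sound}
Let $\Lambda\ge1$, and suppose that $\val\le2^{-24}\Lambda^{-2}$. With probability at least $3/4$, every feasible set has more than $\Lambda B$ gates.
\end{lemma}

\begin{proof}
Fix a set $F$ of at most $\Lambda B$ sites. Given a line and a round, the \textbf{list} of a vertex consists of those labels whose site on this line, in this round, belongs to $F$. The round \textbf{covers} a constraint $uw$ if $\pi_{uw}$ sends some label in the list of $u$ to a label in the list of $w$. These notions depend only on $F$ and on the line, and not on the random choices.

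\medskip\noindent\emph{A satisfied chord needs many covering rounds.}
Let $uw$ be the constraint of a line. If a round does not cover $uw$, then by (D3), for every label $j$, one of the two rungs of label $j$ in that round avoids $F$. Suppose that there are $L$ such rounds. Use a rung of label $j$ that avoids $F$ in the $j$-th of them, and use rails in all other rounds. This route avoids $F$. Since $T=2L$, Lemma~\ref{lem:routes} shows that $F$ satisfies the chord only if more than half of the rounds cover $uw$.

\medskip\noindent\emph{Many lines are likely to fail.}
The $A$ lines of one slope are disjoint. So a line contains on average at most $|F|/A\le4\Lambda n_0T$ sites of $F$. At least half of the $AD$ lines therefore contain at most $8\Lambda n_0T$ sites of $F$. Fix one of them.

In all but a $1/8$ fraction of the rounds, the lists have total size at most $64\Lambda n_0$. Consider such a round. At most $n_0/16$ vertices have lists of more than $2^{10}\Lambda$ labels. By regularity, these vertices are incident to at most a $1/16$ fraction of the constraints.

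Give every other vertex with a non-empty list a uniformly random label from its list. A covered constraint between two such vertices is satisfied with probability at least $(2^{10}\Lambda)^{-2}$. So these constraints make up a fraction of at most $2^{20}\Lambda^2\val\le1/16$. In total, the round covers at most a $1/8$ fraction of the constraints.

For a uniformly random constraint, the expected fraction of covering rounds is thus at most $1/8+1/8=1/4$. By Markov's inequality, more than half of the rounds cover it with probability at most $1/2$.

\medskip\noindent\emph{The union bound.}
The constraints of different lines are chosen independently. So $F$ is feasible with probability at most $2^{-AD/2}=2^{-3AT\nu}$. There are at most $2^{2AT\nu}$ sets of sites. The probability that some set of size at most $\Lambda B$ is feasible is therefore at most $2^{-AT\nu}\le1/4$.
\end{proof}

\subsection{Putting it all together}

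\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Start from a formula of size $m$. Apply Theorem~\ref{thm:lc}, then the construction above, and then Lemma~\ref{lem:interface}. In randomized time $m^{O(\ell)}$ we obtain a feasible edge-weighted planar instance with $n=m^{O(\ell)}$ vertices and costs in $\{0,1\}$. By Lemmas~\ref{lem:interface} and~\ref{lem:routes}, its edges of cost zero provide exactly $r(s,t)-1$ paths for every demand.

Put $\Lambda=2^{\gamma\ell/2-12}$, with $\ell$ large enough that $\Lambda\ge1$. If the formula is satisfiable, then $\OPT\le B$ by Lemma~\ref{lem:complete}. Otherwise $\OPT>\Lambda B$ with probability at least $3/4$, by Lemma~\ref{lem:sound}. So a $\Lambda$-approximation decides satisfiability with bounded error.

For constant $\ell$ the reduction takes polynomial time, and $\Lambda$ can be made an arbitrarily large constant. For $\ell=\lceil(\log m)^{2/\epsilon}\rceil$ it takes quasi-polynomial time. In that case $\log n=O(\ell^{1+\epsilon/2})$, so $\log^{1-\epsilon}n=o(\ell)$, and $\Lambda\ge2^{\log^{1-\epsilon}n}$ for large $m$.
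\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $L$ be large. Take the complete bipartite graph with $n_0=L^2$, let $\Sigma=[L]$, and let the maps $\pi_{uw}$ be independent uniformly random permutations. The number of constraints satisfied by a fixed labeling is binomial with mean $L^3$. By the Chernoff bound, it is at least $6L^3$ with probability at most $2^{-6L^3}$. There are only $L^{2L^2}$ labelings, so some choice of permutations has $\val\le6/L$.

Fix this choice. By Lemmas~\ref{lem:sound} and~\ref{lem:interface}, some outcome of the reduction is a planar instance with $\OPT=\Omega(\sqrt L)\cdot B$.

Now give every gate the value $1/L$. Since the maps are permutations, every rung contains exactly one gate, and so every route contains exactly $L$ gates. By Lemmas~\ref{lem:routes} and~\ref{lem:interface}, this is a feasible solution of the relaxation. As $\nu=2n_0L$, its cost is at most $2AT\nu/L=B$. The zero vector is infeasible, so $\LP>0$.

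The integrality gap is therefore $\Omega(\sqrt L)$, while $k\le L^{O(1)}$. By Theorem~\ref{thm:alg}, $k$ tends to infinity with the gap.
\end{proof}

\end{document}
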